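\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathbb S}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\Cscr}{\mathcal C}
\newcommand{\Sscr}{\mathcal S}
\newcommand{\dd}{\mathbf d}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gkdim}{GKdim}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\triv}{triv}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
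\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Betti numbers of modules over elliptic algebras]{Betti numbers and Hilbert series of modules over elliptic algebras of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a positive multiple, the Betti tables of all finitely generated graded modules over a generic Sklyanin algebra of any dimension, and of all finite dimensional graded modules over a generic Feigin--Odesskii algebra $Q_{n,k}$. Thus the Boij--S\"oderberg conjectures and the multiplicity conjecture hold in this noncommutative setting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
The purpose of this paper is to describe which minimal resolutions and which Hilbert series occur for graded modules over the elliptic algebras of Sklyanin, Feigin and Odesskii. These algebras are the coordinate rings of elliptic deformations of $\PP^{n-1}$. We allow any $n$ and any projective dimension, and we obtain the answer up to a positive multiple (Theorems A and B).

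The earlier classifications concern algebras of dimension three and modules of projective dimension one. Modules of GK-dimension two were treated by Ajitabh \cite{Aj1,Aj2} and De Naeghel \cite{DN}, and modules of GK-dimension three in \cite{DV,DM}. For arbitrary modules an exact classification is not available even over a polynomial ring. What is known there is the classification up to a multiple, conjectured by Boij and S\"oderberg \cite{BS1} and proved in \cite{EFW,ES,BS2}. Erman and Sam \cite{ErS} proposed to look for such a theory over Artin--Schelter regular algebras. We supply it for elliptic algebras. To our knowledge the result is new already for $n=3$.

\subsection{Elliptic algebras}\label{elliptic}
The ground field is $\CC$. Fix an elliptic curve $E=\CC/\Lambda$ with $\Lambda=\ZZ+\ZZ\omega$, coprime integers $n>k\ge1$, and a number $\eta\in\CC\setminus\frac1n\Lambda$. Let $V$ have basis $x_i$, $i\in\ZZ/n$, and let $\theta_i$ be the standard theta functions of order $n$, normalized as in \cite{CKS2}. Define $R(z)\in\End(V\otimes V)$ by
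\[
R(z)(x_i\otimes x_j)=\frac{\theta_0(-z)\cdots\theta_{n-1}(-z)}{\theta_1(0)\cdots\theta_{n-1}(0)}
\sum_{r\in\ZZ/n}\frac{\theta_{j-i+r(k-1)}(\eta-z)}{\theta_{j-i-r}(-z)\,\theta_{kr}(\eta)}\;x_{j-r}\otimes x_{i+r}.
\]
The elliptic algebra of Feigin and Odesskii \cite{OF} is
\[
Q_{n,k}(E,\eta)=TV/(\im R(\eta)).
\]
We call it \emph{generic} if $\eta$ has infinite order in $E$. From now on $A$ denotes a generic $Q_{n,k}(E,\eta)$. By \cite[Theorems 1.1 and 1.3]{CKS2}, $A$ is Koszul of global dimension $n$, with Hilbert series
\begin{equation}\label{hA}
h_A(t)=(1-t)^{-n}.
\end{equation}
For $k=1$ one obtains the $n$-dimensional \emph{Sklyanin algebra}, which is noetherian \cite{TV}. The generic quadratic algebras of \cite{DN} form the case $(n,k)=(3,1)$.

\subsection{Some terminology}
Modules are graded left modules. The results hold equally for right modules (Remark \ref{general}). We call $M$ \emph{perfect} if it has a minimal resolution
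\[
0\to F_n\to\dots\to F_0\to M\to0,\qquad F_i=\bigoplus_jA(-j)^{\beta_{ij}},
\]
with all $F_i$ of finite rank. Finite dimensional modules are perfect, and so are all finitely generated modules if $k=1$. A \emph{table} is a finitely supported array of rational numbers $(\beta_{ij})$ with $0\le i\le n$ and $j\in\ZZ$. The table $\beta(M)=(\beta_{ij})$ above is the \emph{Betti table} of $M$. We have
\[
h_M(t)=(1-t)^{-n}\sum_{i,j}(-1)^i\beta_{ij}t^j .
\]
The order of the pole at $t=1$ is $\gkdim M$. The value of $(1-t)^{\gkdim M}h_M(t)$ at $t=1$ is the \emph{multiplicity} $e_M$. A perfect module is \emph{Cohen--Macaulay} if $\pd M=n-\gkdim M$.

\subsection{Pure diagrams}
A \emph{degree sequence} of length $\ell$, where $0\le\ell\le n$, is a sequence of integers $\dd=(d_0<\dots<d_\ell)$. We put $d_i=\infty$ for $i>\ell$ and order degree sequences termwise. A minimal resolution of length $\ell$ is \emph{pure of type} $\dd$ if each $F_i$ is generated in degree $d_i$. The \emph{pure diagram} $\pi(\dd)$ is the table whose only nonzero entries are
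\[
\pi(\dd)_{i,d_i}=\prod_{0\le m\le\ell,\ m\ne i}|d_m-d_i|^{-1}\qquad(0\le i\le\ell).
\]
These are the coefficients of a divided difference. Hence
\begin{equation}\label{HK}
\sum_i(-1)^i\pi(\dd)_{i,d_i}P(d_i)=0\quad\text{for every polynomial $P$ of degree $<\ell$,}
\end{equation}
and, as $t\to1$,
\begin{equation}\label{lead}
\sum_i(-1)^i\pi(\dd)_{i,d_i}t^{d_i}=\frac{(1-t)^\ell}{\ell!}+O\bigl((1-t)^{\ell+1}\bigr).
\end{equation}

\subsection{Main results}
The following theorem is proved in \S\ref{proofA}.

\begin{theoremA}
Let $A=Q_{n,k}(E,\eta)$ be generic.
\begin{enumerate}
\item Let $M\neq0$ be a perfect $A$-module. There are a unique chain of degree sequences $\dd^1<\dots<\dd^s$ and unique positive rational numbers $c_1,\dots,c_s$ such that
\[
\beta(M)=c_1\pi(\dd^1)+\dots+c_s\pi(\dd^s).
\]
The length of $\dd^1$ is $\pd M$, and the length of $\dd^s$ is $n-\gkdim M$.
\item Every degree sequence of length $n$ is the type of a pure resolution of a finite dimensional $A$-module.
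\item If $k=1$, every degree sequence of length $\ell\le n$ is the type of a pure resolution of a Cohen--Macaulay $A$-module of GK-dimension $n-\ell$.
\end{enumerate}
\end{theoremA}

\begin{corollary}\label{cone}
Let $A$ be a generic $n$-dimensional Sklyanin algebra. For a nonzero table $\beta$ the following are equivalent.
\begin{enumerate}
\item[(a)] A positive multiple of $\beta$ is the Betti table of a finitely generated $A$-module.
\item[(b)] A positive multiple of $\beta$ is the Betti table of a finitely generated module over $\CC[x_1,\dots,x_n]$.
\item[(c)] $\beta$ is a positive rational combination of pure diagrams.
\end{enumerate}
This remains true if the modules are required to be Cohen--Macaulay of GK-dimension $n-\ell$ and the diagrams to have length $\ell$. The case $\ell=n$ holds for every generic $Q_{n,k}(E,\eta)$.
\end{corollary}

\begin{remark}
For $\ell=1$, condition (c) says that generators and relations can be paired off so that each relation has larger degree than its generator. This is the ladder condition of \cite[Theorem A(1)]{DN}.
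\end{remark}

\begin{example}
The multiples in Corollary \ref{cone} cannot be omitted. Let $(n,k)=(3,1)$, and let $l_1,l_2\in A_1$ have no common zero on the cubic $E\subset\PP^2$. A linear syzygy between them would make $\mathcal O_E(1)$ invariant under translation by $\eta$, so there is none. Hence $M=A/(Al_1+Al_2)$ has Hilbert series $1+t$, and its minimal resolution is
\[
0\to A(-4)\to A(-3)^2\to A(-1)^2\to A\to M\to0 .
\]
No module over $\CC[x_1,x_2,x_3]$ has these Betti numbers, since two linear forms cannot generate an ideal of finite codimension.
\end{example}

In \S\ref{proofB} we deduce a description of Hilbert series, and the bounds conjectured in the commutative case by Huneke and Srinivasan (see \cite{BS1,BS2}).

\begin{theoremB}
Let $1\le\ell\le n$ and $0\ne f(t)=\sum_{j\ge0}f_jt^j\in\QQ[t]$. If $f(t)/(1-t)^{n-\ell}$ is the Hilbert series of a Cohen--Macaulay $A$-module of GK-dimension $n-\ell$ generated in degree zero, then
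\begin{equation}\label{mac}
f_0\Big/\binom{\ell-1}{0}\ \ge\ f_1\Big/\binom{\ell}{1}\ \ge\ f_2\Big/\binom{\ell+1}{2}\ \ge\ \cdots\ \ge\ 0 .
\end{equation}
Conversely, if $k=1$ or $\ell=n$, every $f\neq 0$ satisfying \eqref{mac} has a positive multiple which occurs in this way.
\end{theoremB}

\begin{corollary}\label{mult}
Let $M\ne0$ be a perfect $A$-module generated in degree zero, and put $\ell=n-\gkdim M$. Let $\underline d_i$ and $\overline d_i$ be the smallest and the largest degree of a generator of $F_i$. Then
\[
e_M\le\beta_{00}\,\frac{\overline d_1\cdots\overline d_\ell}{\ell!},\qquad\text{and}\qquad
e_M\ge\beta_{00}\,\frac{\underline d_1\cdots\underline d_\ell}{\ell!}\quad\text{if $M$ is Cohen--Macaulay.}
\]
\end{corollary}

\begin{remark}
For $k>1$ we do not settle the existence of pure resolutions of length $0<\ell<n$. We also do not treat points $\eta$ of finite order, or the cubic algebras of \cite{DN}.
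\end{remark}

\begin{remark}
Theorem A(1) is not a consequence of specialization to the polynomial ring, even for very general $\eta$. Specialization controls a Betti table only up to cancellation of consecutive entries, and cancellation does not preserve condition (c); see Example \ref{cancel}.
\end{remark}

Let us indicate how Theorem A is proved. The commutative proofs rely on the action of $\mathrm{GL}(V)$, or on finite maps from products of projective spaces. Neither is available for $A$. Their place is taken by the following three ingredients.
\begin{itemize}
\item The operator $R(z)$ gives an exact tensor functor from modules over degenerate affine Hecke algebras to vector spaces, with the same dimensions as the classical Schur functor (\S\ref{functor}). The construction follows Drinfeld \cite{Dr} and Kang--Kashiwara--Kim \cite{KKK}. The use of Young diagrams with the elliptic $R$-matrix goes back to Cherednik \cite{Ch}.
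\item The pure resolutions of \cite{EFW} depend on a single Pieri map, and so do linear complexes with supernatural cohomology. With suitably placed spectral parameters these maps are linear over the Hecke algebra. Hence both constructions pass to $A$ (\S\ref{super} and \S\ref{A2}). The linear complexes then yield Theorem A(1) by the method of Eisenbud and Schreyer \cite{ES}.
\item A Sklyanin algebra, viewed as a $\ZZ$-algebra, is free over a Sklyanin algebra of dimension one less. This produces the shorter pure resolutions (\S\ref{A3}).
\end{itemize}

\section{Preliminaries}

\subsection{The $R$-matrix}
For an operator $T$ on $V\otimes V$ we write $T_i$ for its action on the factors $i,i+1$ of $V^{\otimes m}$.

\begin{lemma}\label{Rmatrix}
There is a holomorphic function $\check R$, defined near $\ZZ\subset\CC$ and with values in $\End(V\otimes V)$, such that $A=TV/(\im\check R(1))$ and
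\begin{gather*}
\check R(0)=1,\qquad \check R(x)\check R(-x)=1-x^2,\\
\check R_1(x)\check R_2(x+y)\check R_1(y)=\check R_2(y)\check R_1(x+y)\check R_2(x).
\end{gather*}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.6 and \S2]{CKS2}, $R$ satisfies the last equation, $R(0)=1$, and $R(z)R(-z)=c(z)$ for an even scalar function $c$ with $c(\pm\eta)=0$. The transformation rules for $R$ in \cite[\S2]{CKS2} give
\[
c(z+1/n)=c(z),\qquad c(z+\omega/n)=e^{-2\pi i(2nz+\omega)}c(z).
\]
So $c$ has exactly two zeros modulo $\frac1n\Lambda$. They are $\pm\eta$, and they are simple. Since $\eta$ has infinite order, the even function $c(x\eta)/(1-x^2)$ is holomorphic and nonzero near each integer. Choose an even square root $g$ of it near $\ZZ$ with $g(0)=1$, and put $\check R(x)=R(x\eta)/g(x)$.
\end{proof}

\begin{remark}\label{general}
The proofs of Theorem A(1) and A(2) use nothing about $A$ except Lemma \ref{Rmatrix} and \eqref{hA}. Conjugating $\check R$ by the flip shows that they also apply to $A^{\mathrm{op}}$. They apply as well to the symmetric algebra of any involutive solution $T$ of the braid equation for which \eqref{hA} holds, with $\check R(x)=1-xT$. The proof of Theorem A(3) is left-right symmetric.
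\end{remark}

\subsection{Degenerate affine Hecke algebras}\label{hecke}
The algebra $H_m$ is generated by the symmetric group $\Sy_m$, with simple reflections $s_i$, and by commuting elements $y_1,\dots,y_m$. The further relations are
\[
s_iy_i=y_{i+1}s_i-1,\qquad s_iy_j=y_js_i\quad(j\ne i,i+1).
\]
Our general reference is \cite[Chapters 2 and 3]{Kl}. The symmetric polynomials in the $y_i$ are central, and there is an anti-involution fixing all $s_i$ and $y_i$. Giving the $y_i$ degree one defines a filtration with associated graded ring $\CC[y]\rtimes\Sy_m$. So $H_m$ has global dimension at most $m$.

Let $\Cscr_m$ be the category of finite dimensional $H_m$-modules on which the $y_i$ have integer eigenvalues. For $Y\in\Cscr_a$ and $Y'\in\Cscr_b$ put
\[
Y\circ Y'=H_{a+b}\otimes_{H_a\otimes H_b}(Y\boxtimes Y').
\]
This product is exact and associative, and on restriction to symmetric groups it is ordinary induction. For $W\in\Cscr_{a+b}$ we have
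\begin{equation}\label{frob}
\begin{aligned}
\Hom(Y\circ Y',W)&=\Hom_{H_a\otimes H_b}(Y\boxtimes Y',W),\\
\Hom(W,Y'\circ Y)&=\Hom_{H_a\otimes H_b}(W,Y\boxtimes Y').
\end{aligned}
\end{equation}
The second formula follows from the first because duality reverses the product \cite[\S3.7]{Kl}.

For $c\in\ZZ$ the \emph{segment} $[c;m]$ is the one dimensional module with $s_i=1$ and $y_i=c+i-1$. By \eqref{frob} there are associative \emph{multiplication maps}
\[
[c;a]\circ[c+a;b]\to[c;a+b].
\]
We need one consequence of Zelevinsky's classification \cite{Ze}, for whose degenerate version see \cite{Su}: \emph{the products of segments generate the Grothendieck group of $\Cscr_m$.}

For a partition $\alpha$ of $m$, the irreducible $\Sy_m$-module $S^\alpha$ becomes an object of $\Cscr_m$ when $y_i$ acts as the Jucys--Murphy element $\sum_{j<i}(j\,i)$. Suppose that $\gamma$ is obtained from $\alpha$ by adding $e$ boxes to a single row, with contents $c,\dots,c+e-1$. By Young's seminormal form, $S^\alpha\boxtimes[c;e]$ is a direct summand of the restriction of $S^\gamma$. So \eqref{frob} gives nonzero maps
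\begin{equation}\label{pieri}
S^\alpha\circ[c;e]\to S^\gamma\qquad\text{and}\qquad S^\gamma\to[c;e]\circ S^\alpha .
\end{equation}
By Pieri's rule the underlying maps of representations of the symmetric group are unique up to a scalar.

\subsection{A Schur--Weyl functor}\label{functor}
The classical Schur functor $\Phi_0(Y)=V^{\otimes m}\otimes_{\Sy_m}Y$ is exact and turns $\circ$ into $\otimes$. It sends $S^\alpha$ to the Schur module $\Sch_\alpha V$, and the segments with their multiplication maps to the polynomial ring $\Sym V$. Here is its counterpart for $A$.

\begin{proposition}\label{Phi}
There are exact functors $\Phi$ from the categories $\Cscr_m$ to finite dimensional vector spaces with the following properties.
\begin{enumerate}
\item There are natural associative isomorphisms $\Phi(Y\circ Y')\cong\Phi(Y)\otimes\Phi(Y')$.
\item $\Phi([c;m])=A_m$, and $\Phi$ takes the multiplication maps to the multiplication of $A$.
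\item $\dim\Phi(Y)=\dim\Phi_0(Y)$ for all $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Construction.} Put
\[
B_m=\bigoplus_{a\in\ZZ^m}V^{\otimes m}\otimes\CC[[y_1-a_1,\dots,y_m-a_m]].
\]
We regard its elements as $V^{\otimes m}$-valued functions on the formal neighbourhood of $\ZZ^m$. Write $u_i=y_{i+1}-y_i$, and let $f^{(i)}$ be $f$ with the variables $y_i,y_{i+1}$ interchanged. By Lemma \ref{Rmatrix} the operators
\[
\sigma_if=\check R_i(u_i)f^{(i)}/(1-u_i)
\]
are involutions satisfying the braid relations. So they define an action of $\CC(y)\rtimes\Sy_m$ on $B_m\otimes_{\CC[y]}\CC(y)$. The polynomial representation of $H_m$ embeds it in $\CC(y)\rtimes\Sy_m$, by $s_i\mapsto u_i^{-1}\bigl(1-(1-u_i)\sigma_i\bigr)$. Hence $H_m$ acts, with
\begin{equation}\label{si}
s_if=\frac{f-\check R_i(u_i)f^{(i)}}{u_i}.
\end{equation}
As $\check R(0)=1$, the numerator vanishes along $u_i=0$. Thus $H_m$ preserves $B_m$. We make $B_m$ a right module by the anti-involution, and define
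\[
\Phi(Y)=B_m\otimes_{H_m}Y .
\]
This is finite dimensional, because $Y$ is killed by an ideal of finite codimension in $\CC[y]$.

\emph{Step 2. Properties \textup{(1)} and \textup{(2)}.} We have $\Phi(Y\circ Y')=B_{a+b}\otimes_{H_a\otimes H_b}(Y\boxtimes Y')$. The natural map $B_a\otimes B_b\to B_{a+b}$ is linear over $H_a\otimes H_b$, and it is bijective modulo any ideal of finite codimension in $\CC[y]$. This gives (1).

Let $a=(c,c+1,\dots,c+m-1)$. Then $\Phi([c;m])$ is the quotient of the fibre $V^{\otimes m}$ of $B_m$ at $a$ by the values $((s_i-1)f)(a)$. By \eqref{si} these values are $-\check R_i(1)f(s_ia)$, and $f(s_ia)$ is arbitrary. Hence $\Phi([c;m])=A_m$. Under this identification a multiplication map is induced by the identity of $V^{\otimes(a+b)}$. This gives (2).

\emph{Step 3. Exactness.} We show that $\Tor^{H_m}_p(B_m,Y)=0$ for $p>0$. We may assume that $Y$ is killed by a power of a maximal ideal $(z_1,\dots,z_m)$ of $\CC[y]^{\Sy_m}$. In each of the power series rings in $B_m$, the $z_i$ either form a regular sequence or generate the unit ideal. So their Koszul complex on $B_m$ resolves $\overline B=B_m/\sum z_iB_m$. There results a spectral sequence
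\[
H_q\bigl(z_1,\dots,z_m;\Tor_p^{H_m}(B_m,Y)\bigr)\Rightarrow\Tor^{H_m}_{p+q}(\overline B,Y).
\]
Suppose that some $T=\Tor_p^{H_m}(B_m,Y)$ is nonzero, and take $p$ maximal. The $z_i$ act nilpotently on $T$, so their common kernel $H_m(z_1,\dots,z_m;T)$ is nonzero. This corner term survives, whence $\Tor_{p+m}^{H_m}(\overline B,Y)\neq0$. The global dimension is at most $m$, so $p=0$.

\emph{Step 4. Property \textup{(3)}.} Both sides are additive on exact sequences and multiplicative for $\circ$. They agree on segments by \eqref{hA}. Hence they agree on the Grothendieck group.
\end{proof}

Since $\Phi$ and $\Phi_0$ are exact, we obtain the following.

\begin{corollary}\label{transfer}
If $Y_\bullet$ is a complex in $\Cscr_m$, then the homology groups of $\Phi(Y_\bullet)$ and of $\Phi_0(Y_\bullet)$ have the same dimensions. \qed
\end{corollary}

\subsection{Koszul complexes}\label{koszul}
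Let $K_{c,i}$ be the submodule of $[c;1]\circ[c+1;1]\circ\dots\circ[c+i-1;1]$ killed by each of the $i-1$ maps which multiply two adjacent factors. As an $\Sy_i$-module it is the sign representation, and $\Phi_0(K_{c,i})=\bigwedge^iV$. By exactness,
\[
\Phi(K_{c,i})=J_i:=\bigcap_{a+b=i-2}V^{\otimes a}\otimes\im\check R(1)\otimes V^{\otimes b}.
\]
There are inclusions
\begin{equation}\label{comult}
K_{c,i}\subset[c;1]\circ K_{c+1,i-1},\qquad K_{c,i}\subset K_{c,i-1}\circ[c+i-1;1].
\end{equation}
The second inclusion, followed by multiplication, makes $\bigl(K_{c,i}\circ[c+i;j-i]\bigr)_i$ a complex. The functors $\Phi$ and $\Phi_0$ take it to the degree $j$ part of the Koszul complex of $A$ and of $\Sym V$ respectively. By Corollary \ref{transfer}, $J_\bullet\otimes A$ is a resolution of $\CC$ of length $n$. In particular, for any $A$-module $M$,
\begin{equation}\label{betti}
\beta_{ij}(M)=\dim H_i\bigl(J_\bullet\otimes M_{j-\bullet}\bigr).
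\end{equation}

\subsection{Pieri modules}
We recall the commutative result which we are going to transfer. For a partition $\alpha$ and an integer $e\ge1$ put $\alpha(0)=\alpha$, $t_0=0$, and for $i\ge1$
\begin{gather*}
\alpha(i)=(\alpha_1+e,\ \alpha_1+1,\dots,\alpha_{i-1}+1,\ \alpha_{i+1},\alpha_{i+2},\dots),\\
t_i=|\alpha(i)|-|\alpha|=e+i-1+\alpha_1-\alpha_i .
\end{gather*}

\begin{theorem}[{\cite[Theorem 3.2]{EFW}}]\label{EFW}
Let $W$ be a vector space of dimension $w$, where $\alpha_w=0$, and put $S=\Sym W$. Let $P$ be the cokernel of the map
\[
S(-e)\otimes\Sch_{\alpha(1)}W\to S\otimes\Sch_\alpha W
\]
defined by the Pieri inclusion $\Sch_{\alpha(1)}W\subset\Sym^eW\otimes\Sch_\alpha W$. Then $P$ is finite dimensional. For $0\le i\le w$, the representation $\Tor_i^S(\CC,P)$ is $\Sch_{\alpha(i)}W$, placed in degree $t_i$.
\end{theorem}

In particular $P$ vanishes in degrees above $t_w-w=\alpha_1+e-1$.

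\section{Proof of Theorem A}\label{proofA}

\subsection{A set of inequalities}\label{ineq}
Let $\dd$ be a degree sequence of length $\ell$, and let $0\le p<\ell$ be an index with $d_{p+1}=d_p+1$. For a table $\beta$ put
\[
\varphi_{\dd,p}(\beta)=\sum_{i=0}^n\ \sum_{j\le d_i}(-1)^iP(j)\,\beta_{ij},
\qquad\text{where}\quad P(j)=\prod_{\substack{0\le m\le\ell\\ m\ne p,\,p+1}}(d_m-j).
\]
These functionals and the next lemma come from \cite{BS1,ES,BS2}. We include a proof of the precise form that we need.

\begin{lemma}\label{greedy}
Let $\beta\neq0$ be a table with non-negative entries. Assume that $\varphi_{\dd,p}(\beta)\ge0$ for all such pairs $(\dd,p)$ with $\dd$ of length $n$. Then $\beta$ is, in exactly one way, a positive rational combination of pure diagrams whose degree sequences form a chain.
\end{lemma}

\begin{proof}
The inequalities also hold for $\dd$ of length $\ell<n$. To see this, extend $\dd$ by $D,D+1,\dots,D+n-\ell-1$, divide by $D^{n-\ell}$, and let $D\to\infty$.

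We run an algorithm on pairs $(\dd,\beta')$ with two properties:
\begin{itemize}
\item $\beta'$ is non-negative, and $\beta'_{ij}=0$ for $j<d_i$;
\item $\beta-\beta'$ is a non-negative combination of diagrams $\pi(\dd')$, where the $\dd'$ form a chain and $\dd'\le\dd$.
\end{itemize}
Start with $\beta'=\beta$ and a sequence $\dd$ of length $n$ with very negative entries. Let $\ell$ denote the current length of $\dd$. If $\beta'_{\ell j}=0$ for all $j$, delete $d_\ell$ from $\dd$, or stop if $\ell=0$.

Otherwise subtract from $\beta'$ the largest multiple of $\pi(\dd)$ which leaves it non-negative. Let $p\le\ell$ be the largest index for which now $\beta'_{p,d_p}=0$. We claim that $d_{p+1}>d_p+1$. If not, then $p<\ell$ and $\varphi_{\dd,p}$ is defined. By \eqref{HK} it vanishes on $\pi(\dd')$ for all $\dd'\le\dd$, because $P$ has degree $\ell-1$. Therefore
\[
0\le\varphi_{\dd,p}(\beta)=\varphi_{\dd,p}(\beta')=|P(d_p)|\,\beta'_{p,d_p}-|P(d_{p+1})|\,\beta'_{p+1,d_{p+1}}<0,
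\]
which is absurd. So we may replace $d_p$ by $d_p+1$ and continue.

No finite entry of $\dd$ ever exceeds by more than one the largest degree occurring in $\beta$. Hence the algorithm stops, and at that point $\beta'=0$.

For uniqueness, let $\beta=\sum c_i\pi(\dd^i)$ with $c_i>0$ and $\dd^1<\dd^2<\cdots$. Then $\dd^1$ lists the lowest degrees occurring in $\beta$. Some entry of $\pi(\dd^1)$ is shared with no later diagram, so $c_1$ is the largest number with $\beta-c_1\pi(\dd^1)\ge0$. We conclude by induction.
\end{proof}

\begin{example}\label{cancel}
Take $n=2$ and the Betti table of $\CC\oplus\CC(-1)$. Cancel $\beta_{22}$ against one unit of $\beta_{12}$. The resulting table has $\beta_{00}=\beta_{01}=\beta_{12}=\beta_{23}=1$ and $\beta_{11}=2$. On it $\varphi_{(0,1,3),0}$ takes the value $-1$. By Proposition \ref{positive} below, no multiple of it is a Betti table.
\end{example}

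\subsection{Complexes with supernatural cohomology}\label{super}
Over the polynomial ring, the complexes in the next proposition correspond to homogeneous vector bundles; compare \cite{Fl} and \cite[\S6]{ES}.

\begin{proposition}\label{G}
Let $r_1>\dots>r_{n-1}\ge2$ be integers. There exist a constant $\kappa>0$ and a complex
\[
G:\quad 0\to G^0\to\dots\to G^{n-1}\to0
\]
of finitely generated graded free right $A$-modules with the following property. For each integer $t\ge0$, the degree $t$ part of the cohomology of $G$ has dimension $\kappa\prod_m|t-r_m|$, and it lies in cohomological degree $\#\{m\mid r_m>t\}$.
\end{proposition}

\begin{proof}
\emph{Step 1. Construction.} Put $\mu_m=r_m-(n-m)$. Then $\mu$ is a partition with exactly $n-1$ rows. Let $\mu^+$ be obtained by adding a box in row $n$. The content of this box is $c=1-n$. By \eqref{pieri} there is a nonzero map $\rho\colon S^\mu\circ[c;1]\to S^{\mu^+}$. Put $Y_0=S^\mu$. For $i\geq1$ use the first inclusion in \eqref{comult} to define
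\[
Y_i=\ker\Bigl(S^\mu\circ K_{c,i}\to S^\mu\circ[c;1]\circ K_{c+1,i-1}\xrightarrow{\rho\circ1}S^{\mu^+}\circ K_{c+1,i-1}\Bigr).
\]
The second inclusion in \eqref{comult} maps $Y_i$ into $Y_{i-1}\circ[c+i-1;1]$. So for each $t\geq 0$ the modules
\[
C(t)_i=Y_i\circ[c+i;t-i]\qquad(0\le i\le t)
\]
form a subcomplex of the product of $S^\mu$ with the complex of \S\ref{koszul}. The direct sum of the complexes $\Phi(C(t))$ is a complex of free right $A$-modules, with terms $\Phi(Y_i)\otimes A(-i)$.

\emph{Step 2. The homology of $C(t)$.} We compute it after restriction to symmetric groups. Consider the functor $Y\mapsto Y^*\otimes\sgn$. It is exact and contravariant, it commutes with induction products, and it transposes partitions. It exchanges the multiplication maps $\triv_a\circ\triv_b\to\triv_{a+b}$ with the inclusions $\sgn_{a+b}\subset\sgn_a\circ\sgn_b$.

Let $\alpha$ be the transpose of $\mu$ and take $e=1$. Then $\alpha_1=n-1$, and $\alpha(1)$ is the transpose of $\mu^+$. Our functor takes $\rho$ to a Pieri inclusion. Hence it takes $Y_i$ to
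\[
P_i=\coker\bigl(S^{\alpha(1)}\circ\triv_{i-1}\to S^\alpha\circ\triv_i\bigr),
\]
and it takes $C(t)$ to the Koszul complex with terms $P_i\circ\sgn_{t-i}$.

Under Schur--Weyl duality for a space $W$ of large dimension, these become the graded pieces of the module $P$ of Theorem \ref{EFW} and of its Koszul complex. We conclude first that $Y_i=0$ for $i>n-1$. Secondly, $C(t)$ is exact unless $t=t_s$ for some $s\ge0$. In that case its only homology lies in position $i=t_s-s$. It is the irreducible representation indexed by the transpose $\nu$ of $\alpha(s)$.

\emph{Step 3. Dimensions.} Put $G^q=\Phi(Y_{n-1-q})\otimes A(q-n+1)$. Given $s$, let $q$ be the number of rows of $\mu$ of length at least $s$. So $q=\alpha_s$ if $s\ge1$, and $q=n-1$ if $s=0$. Then $t_s=s+n-1-q$, so the homology found in Step 2 lies in cohomological degree $q$. Moreover
\[
\nu=(\mu_1,\dots,\mu_q,\ s,\ \mu_{q+1}+1,\dots,\mu_{n-1}+1),
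\]
and therefore
\[
\nu+(n-1,\dots,1,0)=(r_1,\dots,r_q,\ t_s,\ r_{q+1},\dots,r_{n-1}).
\]
This sequence is strictly decreasing, so $q=\#\{m\mid r_m>t_s\}$. As $s$ varies, $t_s$ runs through the non-negative integers different from all $r_m$.

By Proposition \ref{Phi}(3) and Weyl's dimension formula, the cohomology of $G$ in degree $t_s$ has dimension
\[
\dim\Sch_\nu V=\kappa\prod_m|t_s-r_m|,\qquad\text{where}\quad
\kappa=\frac{\prod_{a<b}(r_a-r_b)}{1!\,2!\cdots(n-1)!}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem A(1)}
The following argument is the one of \cite{ES}, in the form suggested by \cite{EE}. It does not need commutativity once the complexes $G$ are available.

\begin{proposition}\label{positive}
If $M$ is a perfect $A$-module, then $\varphi_{\dd,p}(\beta(M))\ge0$ for every pair $(\dd,p)$ as in \S\ref{ineq} with $\dd$ of length $n$.
\end{proposition}

\begin{proof}
Let $F$ be the minimal resolution of $M$. Choose an integer $u\geq d_n+2$ which exceeds the degrees of all generators of $F$. Apply Proposition \ref{G} to the $n-1$ numbers $u-d_m$ with $m\ne p,p+1$.

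Let $q(j)$ be the number of roots of $P$ which are smaller than $j$, so that $|P(j)|=(-1)^{q(j)}P(j)$. For $j\le u$, the cohomology of $G$ in degree $u-j$ has dimension $\kappa|P(j)|$ and lies in cohomological degree $q(j)$.

Let $T$ be the degree $u$ part of $G\otimes_AF$, where $G^q\otimes_AF_i$ has homological degree $h=i-q$. It is a finite dimensional complex. Since the $G^q$ are free, $T$ is quasi-isomorphic to $(G\otimes_AM)_u$. Hence $T$ is exact in all degrees $h\ge1$.

Filter $T$ by the degree $j$ of the generators of $F$. As $F$ is minimal, its differential strictly lowers $j$. So the differential of the associated graded complex is that of $G$. Cancelling the acyclic parts of the graded pieces, we replace $T$ by a homotopy equivalent complex $T'$ such that
\[
T'_h=\bigoplus_jT'_{h,j},\qquad\dim T'_{h,j}=\kappa\,|P(j)|\,\beta_{h+q(j),\,j},
\]
and such that the differential of $T'$ strictly lowers $j$.

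Let $Z\subset T'_1$ be the space of cycles. By exactness, $\dim Z=\sum_{h\ge2}(-1)^h\dim T'_h$. The differential maps $\bigoplus_{j\le d_p+1}T'_{1,j}$ into $\bigoplus_{j\le d_p}T'_{0,j}$, with kernel contained in $Z$. Therefore
\begin{equation}\label{trunc}
\sum_{j\le d_p}\dim T'_{0,j}-\sum_{j\le d_p+1}\dim T'_{1,j}+\sum_{h\ge2}(-1)^h\dim T'_h\ \ge\ 0 .
\end{equation}

It remains to identify the left hand side with $\kappa\,\varphi_{\dd,p}(\beta(M))$. Let $P(j)\neq0$ and $h=i-q(j)$. Then $(-1)^h|P(j)|=(-1)^iP(j)$, so the signs agree. We must check that $j\le d_i$ holds if and only if
\begin{equation}\label{range}
h\ge2,\quad\text{or}\quad h=1\text{ and }j\le d_p+1,\quad\text{or}\quad h=0\text{ and }j\le d_p.
\end{equation}
Note that $q(j)<p$ implies $j<d_p$, while $q(j)>p$ implies $j>d_p+1$.
\begin{itemize}
\item If $i<p$, then $j\le d_i$ means $h\ge0$. In that case $q(j)<p$, so \eqref{range} holds.
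\item If $i>p+1$, then $j\le d_i$ means $h\ge2$. If $h\leq1$ then $q(j)>p$, so \eqref{range} fails.
\item If $i\in\{p,p+1\}$, then both conditions hold when $q(j)<p$, both fail when $q(j)>p$, and they are identical when $q(j)=p$.
\end{itemize}
So \eqref{trunc} is the required inequality.
\end{proof}

Lemma \ref{greedy} now gives the existence and uniqueness of the decomposition in Theorem A(1). The sequence $\dd^1$ is the longest one, so its length is $\pd M$. The sequence $\dd^s$ is the shortest one. By \eqref{lead} and the positivity of the $c_i$, its length is the order of vanishing of $(1-t)^nh_M(t)$ at $t=1$. This order is $n-\gkdim M$. \qed

\subsection{Proof of Theorem A(2)}\label{A2}
After a shift of grading we may assume $d_0=0$. Put
\[
e=d_1,\qquad\alpha_i=\sum_{m=i+1}^n(d_m-d_{m-1}-1)\quad(1\le i\le n).
\]
Then $\alpha_n=0$ and $t_i=d_i$ for $0\le i\le n$. The boxes of $\alpha(1)$ outside $\alpha$ have contents $\alpha_1,\dots,\alpha_1+e-1$. So \eqref{pieri} gives a nonzero map
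\[
\iota\colon S^{\alpha(1)}\to[\alpha_1;e]\circ S^\alpha .
\]
Write $b=\alpha_1+e$. For $0\le j<e$ put $N_j=[b-j;j]\circ S^\alpha$. For $j\ge e$ let $N_j$ be the cokernel of
\[
[b-j;j-e]\circ S^{\alpha(1)}\xrightarrow{1\circ\iota}[b-j;j-e]\circ[\alpha_1;e]\circ S^\alpha\to[b-j;j]\circ S^\alpha .
\]
The last arrow is a multiplication map. It is defined because $(b-j)+(j-e)=\alpha_1$.

Multiplication induces associative maps $[b-j-m;m]\circ N_j\to N_{j+m}$. Hence
\[
M=\bigoplus_j\Phi(N_j)
\]
is an $A$-module. In the same way $\bigoplus_j\Phi_0(N_j)$ is a module over $\Sym V$. As $\Phi_0(\iota)$ is the Pieri inclusion, this is the module $P$ of Theorem \ref{EFW} for $W=V$. By Proposition \ref{Phi}(3), $M$ has the same Hilbert series as $P$. In particular it is finite dimensional.

For each $j$, the modules $K_{b-j,i}\circ N_{j-i}$ form a complex, by \eqref{comult} and the maps above. The functors $\Phi$ and $\Phi_0$ take it to the degree $j$ part of the Koszul complex of $M$ and of $P$ respectively. By Corollary \ref{transfer} and \eqref{betti}, $M$ and $P$ have the same Betti table. So the minimal resolution of $M$ is pure of type $\dd$, with
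\begin{equation}\label{explicit}
\beta_{i,d_i}(M)=\dim\Sch_{\alpha(i)}\CC^n .
\end{equation}
This proves Theorem A(2). \qed

\subsection{Proof of Theorem A(3)}\label{A3}
We use the description of Sklyanin algebras by theta functions. For $b\in\CC$ let $\Theta_n(b)$ be the $n$-dimensional space of entire functions $f$ with
\[
f(z+1)=f(z),\qquad f(z+\omega)=(-1)^ne^{2\pi i(b-nz)}f(z).
\]
Let $\theta\in\Theta_1(0)$ be nonzero. Its zeros are the points of $\Lambda$. If $k=1$, one can identify $V$ with some $\Theta_n(a)$ in such a way that the relations of $A$ are spanned by the functions
\begin{equation}\label{rel}
\frac{\theta(x-y+(2-n)\eta)}{\theta(x-y+2\eta)}\bigl(u(x+\eta)v(y-\eta)-v(x+\eta)u(y-\eta)\bigr),\qquad u,v\in V.
\end{equation}
See \cite{OF} and \cite[\S3.2]{CKS1}.

A graded algebra $A$ has an associated $\ZZ$-algebra, with components $A_{j-i}$ in bidegree $(i,j)$. Its left modules are the graded left $A$-modules, and its indecomposable projectives are the shifts of $A$. For $n\ge2$ and $a,\tau\in\CC$, with $\tau$ of infinite order in $E$, let $\Sscr_n(a,\tau)$ be the $\ZZ$-algebra generated by
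\[
V_i=\Theta_n(a-2i\tau)\quad\text{in bidegree }(i,i+1),
\]
subject to the following relations in $V_i\otimes V_{i+1}$:
\begin{equation}\label{zrel}
r_{u,v}(x,y)=\frac{\theta(x-y-\tau)}{\theta(x-y)}\bigl(u(x)v(y)-v(x)u(y)\bigr),\qquad u,v\in\Theta_n(a-(2i+1)\tau).
\end{equation}
By translation of the variable, this algebra is independent of $a$ up to isomorphism. Identify $V$ with $V_i$ by $f(z)\mapsto f(z+2i\eta)$, where $\tau=n\eta$. Then \eqref{rel} becomes \eqref{zrel}. So for $n\ge3$, $\Sscr_n(a,\tau)$ is the $\ZZ$-algebra of $Q_{n,1}(E,\tau/n)$.

For $n=2$ there is a single relation in each $V_i\otimes V_{i+1}$. It vanishes on the curve $x-y=\tau$, so it is a tensor of rank two. Choosing bases in the $V_i$ one after the other, we identify $\Sscr_2(a,\tau)$ with the $\ZZ$-algebra of a polynomial ring in two variables.

The next lemma is a noncommutative form of projection from a point of $E$. It is related to the linear modules of \cite{St}.

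\begin{lemma}\label{free}
Let $n\ge3$ and $q\in\CC$. Multiplication of the generators by $\theta(z-q)$ defines a homomorphism
\[
\Sscr'=\Sscr_{n-1}(a-q,\tau)\to\Sscr=\Sscr_n(a,\tau),
\]
and $\Sscr$ is free as a right $\Sscr'$-module.
\end{lemma}

\begin{proof}
Let $W_i(q)\subset V_i$ be the hyperplane of functions vanishing at $q$. Multiplication by $\theta(z-q)$ maps the generators of $\Sscr'$ onto the spaces $W_i(q)$. By \eqref{zrel} it maps relations to relations. So the homomorphism exists.

We claim that for all $i<j$ and all $q$ the space
\[
L_{ij}(q)=\Sscr_{ij}/\Sscr_{i,j-1}W_{j-1}(q)
\]
has dimension at most one. This is clear for $j=i+1$. Let $j>i+1$, and choose $f\in V_{j-1}$ with $f(q)=1$. Right multiplication by $f$ maps $\Sscr_{i,j-1}$ onto $L_{ij}(q)$.

Given $w\in W_{j-2}(q+\tau)$, put $u(z)=w(z)\theta(z-q)/\theta(z-q-\tau)$. This is an element of $\Theta_n(a-(2j-3)\tau)$ vanishing at $q$. Choose $v$ in the same space with $v(q)=1$. Then $r_{u,v}(x,q)=w(x)$, so
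\[
w\otimes f-r_{u,v}\in V_{j-2}\otimes W_{j-1}(q).
\]
Hence $\Sscr_{i,j-2}\,wf$ maps to zero in $L_{ij}(q)$. It follows that $L_{ij}(q)$ is a quotient of $L_{i,j-1}(q+\tau)$, and the claim follows by induction.

By the claim and the graded Nakayama lemma, the right $\Sscr'$-module $\bigoplus_j\Sscr_{ij}$ is generated by one element in each degree $l\ge i$. So there are compatible surjections $\bigoplus_{i\le l\le j}\Sscr'_{lj}\to\Sscr_{ij}$. By \eqref{hA}, both sides have dimension
\[
\sum_{l=i}^j\binom{n-2+j-l}{n-2}=\binom{n-1+j-i}{n-1}.
\]
Hence these surjections are bijective.
\end{proof}

We now show by induction on $n\geq2$ that, for every $\dd$ of length $\ell\le n$, the algebra $\Sscr_n(a,\tau)$ has a module with a pure resolution of type $\dd$ and with Betti table proportional to $\pi(\dd)$. For $n=2$ this is known for the polynomial ring. Let $n\geq3$. If $\ell=n$, it follows from Theorem A(2) and A(1). If $\ell<n$, take such a module over $\Sscr'$. By Lemma \ref{free} the functor $\Sscr\otimes_{\Sscr'}-$ is exact. It carries the minimal resolution of this module to a minimal resolution over $\Sscr$ with the same Betti table.

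By \eqref{lead} the module so obtained has GK-dimension $n-\ell$. It is therefore Cohen--Macaulay. This completes the proof of Theorem A. \qed

\section{Proof of Theorem B and of the corollaries}\label{proofB}

\begin{proof}[Proof of Corollary \ref{cone}]
The equivalence of (b) and (c), in all the stated versions, is the commutative theorem \cite{EFW,ES,BS2}. Theorem A(1) shows that (a) implies (c). It also shows that for a Cohen--Macaulay module of GK-dimension $n-\ell$ only diagrams of length $\ell$ occur. For the converse, clear denominators and take a direct sum of modules provided by Theorem A(3), or by Theorem A(2) if $\ell=n$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $M$ be a module as in the statement. All degree sequences $\dd$ in the decomposition of $\beta(M)$ have length $\ell$ and satisfy $d_0=0$. By Theorem \ref{EFW}, each $\pi(\dd)$ is proportional to the Betti table of a finite dimensional module $P$, generated in degree zero, over the polynomial ring $S$ in $\ell$ variables. So $f(t)$ is a positive combination of Hilbert series of such modules $P$. Each of them satisfies
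\[
(j+1)\dim P_{j+1}\le(\ell+j)\dim P_j\qquad(j\ge0)
\]
by \cite[Theorem 1.1]{BSm}. This gives \eqref{mac}.

Conversely, a polynomial satisfying \eqref{mac} is a non-negative rational combination of the polynomials
\[
\sum_{j<m}\binom{\ell-1+j}{j}t^j\qquad(m\ge1).
\]
Such a polynomial is the Hilbert series of $S/S_{\ge m}$, whose resolution is pure of type $(0,m,m+1,\dots,m+\ell-1)$. A direct sum of Cohen--Macaulay $A$-modules with pure resolutions of these types, with suitable multiplicities, has the required Hilbert series.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}]
Write $\beta(M)=\sum c_m\pi(\dd^m)$ as in Theorem A(1). Every $\dd^m$ starts with $0$ and has length at least $\ell$. By \eqref{lead},
\[
e_M=\sum\frac{c_m}{\ell!}=\sum c_m\,\pi(\dd^m)_{00}\,\frac{d_1^m\cdots d_\ell^m}{\ell!},
\]
where the sums run over the $\dd^m$ of length exactly $\ell$. Now $\underline d_i\le d_i^m\le\overline d_i$. Moreover $\sum c_m\pi(\dd^m)_{00}\le\beta_{00}$, with equality if $M$ is Cohen--Macaulay. Both bounds follow.
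\end{proof}

\appendix
\section{Pure resolutions for $n=3$ up to $d_3=5$}
Let $A$ be a generic three dimensional Sklyanin algebra. For each degree sequence with $d_0=0$ and $d_3\le5$, the table gives the partition $\alpha$ used in \S\ref{A2}, the Betti numbers \eqref{explicit}, and the Hilbert series of the resulting module. By Theorem A, the Betti table of any finite dimensional module with $M_{<0}=M_{>2}=0$ is a non-negative combination of these tables and their shifts.
\[
\begin{array}{|c|c|c|l|}
\hline
\dd&\alpha&\text{Betti numbers}&h_M(t)\\
\hline
(0,1,2,3)&\emptyset&1,\ 3,\ 3,\ 1&1\\
\hline
(0,1,2,4)&(1,1)&3,\ 8,\ 6,\ 1&3+t\\
(0,1,3,4)&(1)&3,\ 6,\ 6,\ 3&3+3t\\
(0,2,3,4)&\emptyset&1,\ 6,\ 8,\ 3&1+3t\\
\hline
(0,1,2,5)&(2,2)&6,\ 15,\ 10,\ 1&6+3t+t^2\\
(0,1,3,5)&(2,1)&8,\ 15,\ 10,\ 3&8+9t+3t^2\\
(0,1,4,5)&(2)&6,\ 10,\ 10,\ 6&6+8t+6t^2\\
(0,2,3,5)&(1,1)&3,\ 15,\ 15,\ 3&3+9t+3t^2\\
(0,2,4,5)&(1)&3,\ 10,\ 15,\ 8&3+9t+8t^2\\
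(0,3,4,5)&\emptyset&1,\ 10,\ 15,\ 6&1+3t+6t^2\\
\hline
\end{array}
\]

\begin{thebibliography}{99}

\bibitem{Aj1} K. Ajitabh, \emph{Modules over elliptic algebras and quantum planes}, Proc. London Math. Soc. (3) \textbf{72} (1996), 567--587.

\bibitem{Aj2} K. Ajitabh, \emph{Existence of critical modules of GK-dimension 2 over elliptic algebras}, Proc. Amer. Math. Soc. \textbf{128} (2000), 2843--2849.

\bibitem{BSm} M. Boij and G. G. Smith, \emph{Cones of Hilbert functions}, Int. Math. Res. Not. (2015), no.~20, 10314--10338.

\bibitem{BS1} M. Boij and J. S\"oderberg, \emph{Graded Betti numbers of Cohen--Macaulay modules and the multiplicity conjecture}, J. London Math. Soc. (2) \textbf{78} (2008), 85--106.

\bibitem{BS2} M. Boij and J. S\"oderberg, \emph{Betti numbers of graded modules and the multiplicity conjecture in the non-Cohen--Macaulay case}, Algebra Number Theory \textbf{6} (2012), 437--454.

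\bibitem{Ch} I. V. Cherednik, \emph{On $R$-matrix quantization of formal loop groups}, Group theoretical methods in physics, Vol.~II (Yurmala, 1985), VNU Sci. Press, Utrecht, 1986, 161--180.

\bibitem{CKS1} A. Chirvasitu, R. Kanda and S. P. Smith, \emph{Feigin and Odesskii's elliptic algebras}, J. Algebra \textbf{581} (2021), 173--225.

\bibitem{CKS2} A. Chirvasitu, R. Kanda and S. P. Smith, \emph{Elliptic R-matrices and Feigin and Odesskii's elliptic algebras}, Selecta Math. (N.S.) \textbf{29} (2023), Paper No.~31; arXiv:2006.12283.

\bibitem{DN} K. De Naeghel, \emph{Hilbert series of modules of GK-dimension two over elliptic algebras}, arXiv preprint, June 2006.

\bibitem{DM} K. De Naeghel and N. Marconnet, \emph{Ideals of cubic algebras and an invariant ring of the Weyl algebra}, J. Algebra \textbf{311} (2007), 380--433.

\bibitem{DV} K. De Naeghel and M. Van den Bergh, \emph{Ideal classes of three dimensional Artin--Schelter regular algebras}, J. Algebra \textbf{283} (2005), 399--429.

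\bibitem{Dr} V. G. Drinfeld, \emph{Degenerate affine Hecke algebras and Yangians}, Funct. Anal. Appl. \textbf{20} (1986), 58--60.

\bibitem{EE} D. Eisenbud and D. Erman, \emph{Categorified duality in Boij--S\"oderberg theory and invariants of free complexes}, J. Eur. Math. Soc. \textbf{19} (2017), 2657--2695.

\bibitem{EFW} D. Eisenbud, G. Fl{\o}ystad and J. Weyman, \emph{The existence of equivariant pure free resolutions}, Ann. Inst. Fourier \textbf{61} (2011), 905--926.

\bibitem{ES} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

\bibitem{ErS} D. Erman and S. V Sam, \emph{Questions about Boij--S\"oderberg theory}, Proc. Sympos. Pure Math. \textbf{95} (2017), 285--304.

\bibitem{Fl} G. Fl{\o}ystad, \emph{Exterior algebra resolutions arising from homogeneous bundles}, Math. Scand. \textbf{94} (2004), 191--201.

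\bibitem{KKK} S.-J. Kang, M. Kashiwara and M. Kim, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}, Invent. Math. \textbf{211} (2018), 591--685.

\bibitem{Kl} A. Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge Tracts in Math. \textbf{163}, Cambridge Univ. Press, 2005.

\bibitem{OF} A. V. Odesskii and B. L. Feigin, \emph{Sklyanin elliptic algebras}, Funct. Anal. Appl. \textbf{23} (1989), 207--214.

\bibitem{St} J. M. Staniszkis, \emph{Linear modules over Sklyanin algebras}, J. London Math. Soc. (2) \textbf{53} (1996), 464--478.

\bibitem{Su} T. Suzuki, \emph{Rogawski's conjecture on the Jantzen filtration for the degenerate affine Hecke algebra of type A}, Represent. Theory \textbf{2} (1998), 393--409.

\bibitem{TV} J. Tate and M. Van den Bergh, \emph{Homological properties of Sklyanin algebras}, Invent. Math. \textbf{124} (1996), 619--647.

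\bibitem{Ze} A. V. Zelevinsky, \emph{Induced representations of reductive $\mathfrak p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980), 165--210.

\end{thebibliography}

\end{document}
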